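\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{stel}[lemma]{Theorem}

\begin{document}
\title{Uniformization of Orbifolds by Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any compact orbifold $\cM$, we construct a closed aspherical manifold and a finite group acting on it, whose orbit space is the underlying space of $\cM$. The isotropy groups of the action exceed those of $\cM$ only by elementary abelian 2-groups. Hence, away from the prime 2, the cohomology of $\cM$ is that of a discrete group acting properly on $\R^n$. In particular, every closed smooth manifold is the quotient of $\R^n$ by a properly discontinuous group.
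\end{abstract}

\section*{Introduction.}
The basic example of an orbifold is the quotient of a manifold by a discrete group $\Gamma$ acting properly. The best case is that in which the manifold is contractible. All information is then held by one group, and the cohomology of the orbifold is that of $\Gamma$. A general orbifold is far from this case; Thurston's `teardrop' is not covered by any manifold at all. Accordingly, Moerdijk and Pronk \cite{MP} compute orbifold cohomology without a global group, from a triangulation of the underlying space and the local isotropy groups.

We will show that a global group can always be found, in every dimension, once branching of order two is allowed. A {\it 2-branching} is a map of orbifolds which leaves the underlying space unchanged and multiplies the isotropy groups by elementary abelian 2-groups (see Section~\ref{basic}).

\paragraph{Theorem A.} {\it Let $\cM$ be a compact orbifold of dimension $n$, with underlying space $M$. There exist a closed smooth manifold $N$ with universal cover homeomorphic to $\R^n$, a finite group $G$ acting smoothly on $N$, and a 2-branching $[N/G]\to\cM$. Thus
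$$M\cong N/G\cong \R^n/\Gamma,$$
where $\Gamma$ is the group of all lifts of elements of $G$ to the universal cover. Any local system $\cA$ of $\Z[1/2]$-modules on $\cM$ determines a $\Gamma$-module $A$, and there is a natural isomorphism $H^*(\cM,\cA)\cong H^*(\Gamma,A)$.}

\paragraph{}The theorem is already of interest when $\cM$ is a manifold, and in this case it can be sharpened.

\paragraph{Theorem B.} {\it Every closed connected smooth or PL manifold of dimension $n$ is the orbit space of a group $(\Z/2)^r$, with $r\le n(n+1)$, acting by isometries on a closed manifold with a piecewise Euclidean metric of nonpositive curvature. For $n\le4$, and without the bound on $r$, the metric can be taken piecewise hyperbolic of curvature $\le-1$.}

\paragraph{}These results bear on two known questions. Gromov \cite{Gr2} asked whether every closed smooth manifold is the quotient of hyperbolic space by a discrete group of isometries. For orientable 3-manifolds this is true \cite{HLMW}. For fundamental groups there are universality results of Panov and Petrunin \cite{PP}. For homotopy types, and without the curvature condition, Leary and Nucinkis \cite{LN} showed that every connected complex is homotopy equivalent to the orbit space of a proper action on a contractible complex; see also \cite{Le,Kim}. Hyperbolization \cite{Gr1,DJ} gives maps of degree one from aspherical manifolds, but these are not quotient maps. Theorem~B realizes the manifold itself, in its own dimension. It answers Gromov's question with nonpositive curvature in place of constant curvature, and in dimension four with negative curvature. It does not decide the question for constant curvature.

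Secondly, Fulton asked whether a variety with quotient singularities is always the quotient of a smooth variety by a finite group. Geraschenko and Satriano \cite{GS} proved this for quasi-projective torus quotients, and Kresch and Vistoli \cite{KV} constructed smooth finite covers which need not be Galois. Theorem~A answers the corresponding question for compact smooth orbifolds, with arbitrary isotropy. As far as we know, even this part of it is new.

The proof has two independent steps. In the first we remove the isotropy by a finite branched cover. The obstructions are killed by passing to multiples, an idea used for vector bundles by Pardon \cite{Pa}, together with an argument in the manner of Quillen's plus construction. In the second we make a manifold aspherical. Here we use Davis's reflection group trick \cite{Da1}, but only with the rotation subgroups, whose orbit spaces are manifolds (cf.\ \cite{La2}). The new point is to apply it along $n+1$ transverse hypersurfaces in succession, without changing the underlying space.

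After some preliminaries, we state the two steps and describe the explicit part of the construction in Section~\ref{constr}. The teardrop is treated in Section~\ref{ex}, and the proofs occupy Sections~\ref{curv} and~\ref{class}.

\section{Preliminaries.}

\subsection{Basic definitions.}\label{basic}
Orbifolds are smooth, effective and connected, and are given by atlases of charts $(\tilde U,H)$ as in \cite{MP}. We write $[N/G]$ for the orbifold defined by a proper effective action of a discrete group $G$ on a manifold $N$. The orthonormal frame bundle of an $n$-dimensional orbifold $\cM$ is a manifold on which $O(n)$ acts with finite stabilizers, and the slices of this action form an atlas for $\cM$. All our maps of orbifolds are induced by equivariant maps of manifolds.

Let $\ell$ be a prime. A map $\cN\to\cM$ is an {\it $\ell$-branching} if it induces a homeomorphism of underlying spaces and has the following local form. Centred at each point there are charts $(\tilde V,H\times R)$ and $(\tilde U,H)$, with $R$ an elementary abelian $\ell$-group, in which it is given by a smooth $H$-equivariant map $\tilde V\to\tilde U$ inducing a homeomorphism $\tilde V/R\cong\tilde U$. A composite of $\ell$-branchings is an $\ell$-branching.

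\subsection{Triangulations and dual cells.}\label{dual}
A triangulation of a smooth manifold is {\it smooth} if it embeds each closed simplex smoothly. A closed manifold with a smooth action of a finite group has an equivariant smooth triangulation \cite{Il1}.

Let $K$ be the barycentric subdivision of an $n$-dimensional complex $J$ of convex cells. We identify simplices with their sets of vertices. Then $K$ is {\it flag}: pairwise adjacent vertices span a simplex. Moreover, each subcomplex of $J$ is {\it full} in $K$: it contains every simplex whose vertices it contains. Give the barycentre of an $s$-cell the {\it colour} $s$, so that adjacent vertices have different colours. Let $t_v$ be the barycentric coordinate of a vertex $v$. The {\it colour coordinate} $t_s$ is the sum of the $t_v$ over the vertices of colour $s$.

The {\it dual cell} of a simplex $\tau$ is
$$D(\tau)=\{x\mid t_v(x)=\max\nolimits_w t_w(x)\mbox{ for all }v\in\tau\}.$$
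We recall a standard fact of PL topology.

\begin{lemma}\label{dualcell}
Let $B$ be a subcomplex which is a PL manifold. Then $B\cap D(\tau)$ is empty unless $\tau\subseteq B$. In that case it is a PL ball of dimension $\dim B-\dim\tau$, whose boundary is the union of $\partial B\cap D(\tau)$ and the sets $B\cap D(\tau')$ with $\tau'\supsetneq\tau$.
\end{lemma}

A {\it simple ball} is a PL $n$-ball $C$ with finitely many subpolyhedra, its {\it facets}, subject to the following condition. For $k\ge0$, each nonempty intersection of $k$ facets (a {\it face}) is a PL ball of dimension $n-k$, whose boundary is the union of its intersections with the other facets. The faces form a regular cell complex. The nerve of the family of facets is dual to $\partial C$, hence is a PL sphere. We call $C$ {\it flag} if this nerve is flag.

\subsection{Sheaf cohomology.}
We use the sheaves on orbifolds, and their cohomology, as described in \cite[Section 1.3]{MP}.

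\begin{lemma}\label{leray}
Let $\pi\colon\cN\to\cM$ be an $\ell$-branching and $\cA$ a sheaf of $\Z[1/\ell]$-modules on $\cM$. Then $\pi^*\colon H^*(\cM,\cA)\to H^*(\cN,\pi^*\cA)$ is an isomorphism.
\end{lemma}

\paragraph{Proof.} At the centre $u$ of a chart as above, the stalk of $R^q\pi_*\pi^*\cA$ is $H^q(R,\cA_u)$, with $R$ acting trivially. This is $\cA_u$ for $q=0$, and zero otherwise. So the Leray spectral sequence collapses.

\section{Branched covers for orbifolds.}\label{constr}

\subsection{Finite covers.}
The first step works at any prime.

\begin{stel}\label{finite}
Let $\cM$ be a compact orbifold and $\ell$ a prime. There exist a closed connected smooth manifold $Q$, a finite group $F$ acting smoothly on $Q$, and an $\ell$-branching $[Q/F]\to\cM$.
\end{stel}

The proof will be given in Section~\ref{class}. By Lemma~\ref{leray}, applied for $\ell=2$ and $\ell=3$, the cohomology of a compact orbifold localized at any prime is therefore the equivariant cohomology of a finite group action on a closed manifold. We now turn to the second step.

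\subsection{The chambers.}\label{chambers}
Fix a closed connected triangulated PL manifold $Q$ of dimension $n\ge1$, with an effective simplicial action of a finite group $F$. Let $K$ be the barycentric subdivision, with its invariant colour coordinates $t_0,\ldots,t_n$. Put
$$c=\frac1{n+2},\qquad h_j=t_j-c,\qquad W_j=h_j^{-1}(0)\qquad(0\le j\le n).$$
The {\it chamber} of a simplex $\sigma$ of $K$ is
$$C_\sigma=\{t_v\ge c\mbox{ for }v\in\sigma,\ \ t_v\le c\mbox{ for }v\notin\sigma\}.$$
For $\eta\in\{\pm1\}^{n+1}$, the set $Q_\eta=\{\eta_jh_j\ge0\mbox{ for all }j\}$ is the disjoint union of the chambers of the simplices whose set of colours is $\{j\mid\eta_j=1\}$.

\begin{lemma}\label{chamber}
Each $C_\sigma$ is a simple ball, with as facets the nonempty sets $C_\sigma\cap\{t_v=c\}$. Each facet lies in one $W_j$, and facets in the same $W_j$ are disjoint.
\end{lemma}

\paragraph{Proof.} Since $(n+1)c<1$, some $t_v$ exceeds $c$ at every point. So the nonempty intersections of facets correspond to the pairs of simplices $\emptyset\ne\sigma'\subseteq\sigma\subseteq\tau$. They are given by
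$$t_v\ge c\ \ (v\in\sigma'),\qquad t_v=c\ \ (v\in\tau-\sigma'),\qquad t_v\le c\ \ (v\notin\tau).$$
This set meets a simplex $\rho\supseteq\tau$ in a polytope of the combinatorial type $\sigma'\times[0,c]^{\rho-\tau}$. Hence it is PL homeomorphic to the product of $\sigma'$ with the cone on the link of $\tau$. This is a ball of codimension $|\tau-\sigma'|$, whose boundary is where one more $t_v$ equals $c$. The last assertion holds because vertices of equal colour are not adjacent.

\paragraph{}The chambers are in general not flag. We will correct this by subdividing their facets, one hypersurface $W_j$ at a time.

Let $J_0$ be the cell complex obtained by cutting the simplices of $K$ along all the $W_j$. For $j=0,\ldots,n$, let $K_j$ be the barycentric subdivision of $J_j$, with colour coordinates $g^j_0,\ldots,g^j_n$ and dual cells $D_j(\tau)$. Let $J_{j+1}$ be the complex of the cells $\rho\cap D_j(\tau)$, for simplices $\tau\subseteq\rho$ of $K_j$, and their faces. All these complexes and functions are $F$-invariant.

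\paragraph{Step $j$.} In every chamber, replace each facet $B\subseteq W_j$ by the sets $B\cap D_j(v)$, where $v$ runs through the vertices of $K_j$ in $B$. We say that $B\cap D_j(v)$ has {\it type} $(j,s)$ if $v$ has colour $s$.

\paragraph{}The faces present before step $j$ are subcomplexes of $J_j$. After steps $0,\ldots,n$, every facet has a type. The facets of a chamber $C$ of type $(j,s)$ are disjoint, and their union is
\begin{equation}\label{type}
\{x\in C\mid h_j(x)=0,\ \ g^j_s(x)=\max\nolimits_r g^j_r(x)\}.
\end{equation}

\subsection{The space $N$.}
Let $N$ be the space of pairs $(x,y)$, where $x\in Q$ and $y=(y^j_s)_{0\le j,s\le n}$ is a real matrix, such that for each $j$
\begin{equation}\label{eqs}
(y^j_0)^2+g^j_0(x)=\cdots=(y^j_n)^2+g^j_n(x),\qquad y^j_0y^j_1\cdots y^j_n=h_j(x).
\end{equation}
The group $F$ acts on $N$ through $x$. Let $E\cong(\Z/2)^{n(n+1)}$ be the group which changes an even number of signs in each row $y^j$. Then $F\times E$ acts on $N$.

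\begin{stel}\label{asph}
{\rm(i)} The projection induces a homeomorphism $N/E\cong Q$.

{\rm(ii)} $N$ is homeomorphic to a cube complex which is a closed PL manifold of nonpositive curvature. The homeomorphism can be chosen $E$-equivariant.

{\rm(iii)} Suppose that $Q$, the action and the triangulation are smooth. Then $h_j$ and $g^j_s$ can be replaced by smooth invariant functions, in such a way that {\rm(i)} and {\rm(ii)} still hold and $N$ is a smooth submanifold of $Q\times\R^{(n+1)^2}$.
\end{stel}

The proof will be given in Section~\ref{curv}.

\section{Example: the teardrop orbifold.}\label{ex}
Let $\cM$ be the Riemann sphere, with coordinate $u$, and with one cone point of order $m\ge2$ at $u=\infty$. In dimension two, a 2-branching adds cone points of order two, and both steps can be carried out by hand.

For the first, let the dihedral group $F$ of order $2m$ act on the $z$-sphere $Q$, with invariant function $u=z^m+z^{-m}$. Then $[Q/F]\to\cM$ is a 2-branching, with new cone points at $u=\pm2$. For the second, let $N$ be the double cover of $Q$ given by
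$$w^2=(u-3)/(u-4).$$
It is branched over $4m$ points, so it has genus $2m-1$ and is aspherical. The group $G=F\times\Z/2$ acts on it, with two further cone points at $u=3,4$. Hence $\Gamma$ is the Fuchsian group
$$\Gamma=\langle x,a_1,\ldots,a_4\mid x^m=a_i^2=xa_1a_2a_3a_4=1\rangle.$$
By Lemma~\ref{leray}, for a $\Z[1/2]$-module $A$ with trivial action, the groups $H^q(\Gamma,A)$ are those computed simplicially in \cite[Section 3]{MP}. They are $A$, $0$, $A$ for $q=0,1,2$, and $H^q(\Z/m,A)$ for $q>2$. The restriction on the coefficients is needed: $H^1(\Gamma,\Z/2)\ne0$, whereas the teardrop is simply connected.

\section{Nonpositive curvature.}\label{curv}

\subsection{The cube complex.}\label{cube}

\begin{prop}\label{flag}
After steps $0,\ldots,n$, each chamber is a flag simple ball.
\end{prop}

\paragraph{Proof.} Consider step $j$. Call the facets it creates {\it new}, and those which it leaves alone {\it old}. New facets which meet come from the same $B\subseteq W_j$, by Lemma~\ref{chamber}. Consider new facets $B\cap D_j(v_i)$, for $0\le i\le k$, and old facets $B_1,\ldots,B_l$. Their intersection is empty unless $\tau=\{v_0,\ldots,v_k\}$ is a simplex, and then it equals
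\begin{equation}\label{face}
(B\cap B_1\cap\cdots\cap B_l)\cap D_j(\tau).
\end{equation}
By Lemma~\ref{dualcell}, this is empty or a ball of dimension $n-(k+1+l)$, with the required boundary. So the chamber remains a simple ball.

Now suppose that these facets meet pairwise. Then the $v_i$ are pairwise adjacent, so $\tau$ is a simplex of the flag complex $K_j$. Also each $v_i$ lies in $B$ and in all of $B_1,\ldots,B_l$. These are subcomplexes of $J_j$, hence full in $K_j$, so they all contain $\tau$. Therefore (\ref{face}) is nonempty.

Thus, after step $j$, a family of pairwise intersecting facets without a common point contains no new facet. Suppose there is such a family after step $n$. It contains no facet created in step $n$, so it was present after step $n-1$. Hence it contains no facet created in that step either, and so on. But every facet was created in some step, which is a contradiction.

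\paragraph{Proof of Theorem \ref{asph}(i) and (ii).} Write $\lambda_j$ for the common value of the sums in (\ref{eqs}). Then
$$(y^j_s)^2=\lambda_j-g^j_s(x),\qquad\prod\nolimits_s(\lambda_j-g^j_s(x))=h_j(x)^2.$$
For $\lambda_j\ge\max_s g^j_s(x)$ the product increases strictly from $0$ to $\infty$. So $\lambda_j$ and the $|y^j_s|$ are continuous functions of $x$, and $N$ is compact. Moreover, $y^j_s=0$ precisely when $h_j(x)=0$ and $g^j_s(x)$ is maximal in its row. If $h_j(x)\ne0$, the product of the signs in the row $y^j$ is prescribed. If $h_j(x)=0$, the signs are arbitrary, but one entry vanishes. In either case the solutions form one orbit under even sign changes. This proves (i).

For a matrix of signs $\epsilon=(\epsilon^j_s)$, let $N_\epsilon$ be the part of $N$ where all $\epsilon^j_sy^j_s\ge0$. By the above, $N_\epsilon$ projects homeomorphically onto $Q_\eta$, where $\eta_j=\prod_s\epsilon^j_s$. So it is a disjoint union of chambers. By (\ref{type}), the equation $y^j_s=0$ defines their facets of type $(j,s)$.

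The open faces of all these chambers are therefore the components of the sets on which each $y^j_s$ has a constant sign $+$, $0$ or $-$. They make $N$ a regular cell complex. Let $\Phi$ be a face of codimension $k$, so that exactly $k$ coordinates vanish on it. For each way of giving these coordinates signs from $\{+,0,-\}$, there is exactly one face containing $\Phi$ with those signs. Indeed, this can be checked in a single $N_\epsilon$, where it holds because the chambers are simple balls. So the faces containing $\Phi$ are ordered like the faces of a $k$-cube, with inclusions reversed.

It follows that the order complex of the poset of faces is the barycentric subdivision of a cube complex. This has one vertex for each chamber, and the link of that vertex is the nerve of the facets of the chamber. By Proposition~\ref{flag}, the links are flag PL spheres. So the cube complex is a PL manifold, and it has nonpositive curvature by Gromov's link criterion \cite{Gr1}.

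Finally, a regular cell complex is homeomorphic to its order complex, by a choice of cone structure on each cell. Each face of $N$ projects injectively to $Q$, so its stabilizer in $E$ fixes it pointwise. Hence the cone structures can be chosen $E$-invariantly, and PL with respect to $Q$. This proves (ii).

\subsection{Smoothing.}
The proof just given uses only the signs of the $h_j$, and the sets on which $g^j_s$ is maximal in its row. We show that these can be realized by smooth functions.

Let $\Sigma$ be a finite partition of $\R^k$ into relatively open convex polyhedra, called {\it strata}, such that the closure of each stratum is a union of strata. A map on a simplicial complex is {\it transverse} if its restriction to each open simplex is transverse to each stratum.

\begin{lemma}\label{smooth}
Let $L$ be an equivariant smooth triangulation of $Q$. Let $t\colon Q\to\R^k$ be invariant, affine on simplices, and transverse. Then there exist a smooth invariant transverse map $g\colon Q\to\R^k$, and an equivariant homeomorphism $\psi$ of $Q$ which maps each closed simplex diffeomorphically onto itself, such that $g(\psi(x))$ and $t(x)$ always lie in the same stratum.
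\end{lemma}

\paragraph{Proof.} The map $t$ is Lipschitz. Let $g$ be obtained from it by convolution in charts, a partition of unity, and averaging over $F$. As the radius of convolution tends to zero, $g\to t$ uniformly. Since $dt$ is bounded, also $dg(\xi)\to dt(\xi)$ locally uniformly, for any continuous local vector field $\xi$ for which $dt(\xi)$ is constant. Put $g_u=(1-u)t+ug$ for $0\le u\le1$.

Let $x$ lie in the open simplex $\rho$, and let $\kappa$ be the stratum of $t(x)$. Choose vectors $\xi_1,\ldots,\xi_r$ tangent to $\rho$, such that the $dt(\xi_i)$ form a basis modulo the directions of $\kappa$. Extend them as constant vector fields to all simplices containing $\rho$. On the open star of $\rho$ these fields are continuous and tangent to all simplices, and $dt(\xi_i)$ is constant. Choose a neighbourhood $U_x$ of $x$, with compact closure in this star, such that $t(\overline U_x)$ meets only strata whose closures contain $\kappa$.

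Finitely many $U_x$ cover $Q$. So we may choose the radius so small that on each of these, and for all $u$, the $dg_u(\xi_i)$ still form a basis modulo $\kappa$, and $g_u$ still meets only such strata. Then every $g_u$ is transverse. Moreover, on $U_x\times[0,1]$ there is a unique combination $\xi=\sum a_i\xi_i$ for which the derivative of $g_u$ along $\partial_u+\xi$ is parallel to $\kappa$. The $a_i$ are continuous, and smooth on each simplex. At every point this derivative is in particular parallel to the stratum containing the value of $g_u$.

The last property is preserved by convex combinations. So a smooth partition of unity and an average over $F$ give an invariant field $\partial_u+\xi$ on $Q\times[0,1]$ which has it. This field is smooth on each closed simplex and tangent to its faces. Within each open simplex it is tangent to the submanifolds $\{(x,u)\mid g_u(x)\in\kappa\}$, so its flow preserves them. Let $\psi$ be the flow from $u=0$ to $u=1$.

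\paragraph{Proof of Theorem \ref{asph}(iii).} First apply the lemma to $K$ and $(h_0,\ldots,h_n)$, with the strata defined by the signs of the coordinates. This map is transverse, because the $j$ with $h_j(x)=0$ form a proper subset of the colours of the open simplex containing $x$. Compose the triangulation with $\psi$. It remains smooth, and the signs of the $h_j$ are now those of smooth functions.

Next, for $j=0,\ldots,n$ in turn, apply the lemma to $K_j$ and $(g^j_0,\ldots,g^j_n)$. This time the strata are defined by the set of indices at which the maximum is attained. The map is transverse, because these indices are colours of the open simplex containing $x$. Each $\psi$ preserves the simplices of $K_j$, and hence the preimages of strata under all earlier maps. So we end with smooth invariant functions, again denoted $h_j$ and $g^j_s$, to which Section~\ref{cube} applies.

Take a point $(x,y)\in N$, and put $I_j=\{s\mid y^j_s=0\}$. When $I_j$ is nonempty, choose $s_j\in I_j$. We claim that the functions
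\begin{equation}\label{active}
h_j,\qquad g^j_s-g^j_{s_j}\qquad(I_j\ne\emptyset,\ s\in I_j-\{s_j\})
\end{equation}
have independent differentials at $x$. For the $h_j$ this follows from transversality. On the open simplex of $K_j$ containing $x$, all the $h_i$ in (\ref{active}) vanish, and so do the differences with upper index less than $j$. The differences with upper index $j$ have independent differentials along this simplex. The claim follows by induction on $j$.

If $I_j$ is empty, then $\lambda_j$ and $y^j$ are locally smooth functions of $x$. Otherwise, the $y^j_s$ with $s\notin I_j$ are locally smooth functions of $x$ and $y^j_{s_j}$. The remaining equations (\ref{eqs}) read
$$g^j_s-g^j_{s_j}=(y^j_{s_j})^2-(y^j_s)^2\quad(s\in I_j-\{s_j\}),\qquad h_j=b_j\prod\nolimits_{s\in I_j}y^j_s,$$
with $b_j$ smooth. At the given point, the right hand sides have derivative zero in the $x$-direction. By the claim and the implicit function theorem, $N$ is a smooth submanifold.

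\subsection{Dimension four.}
An {\it empty square} in a simplicial complex is a 4-cycle without diagonals. Przytycki and \'Swi\c{a}tkowski \cite{PS} give a fixed pattern for subdividing simplices of dimension at most three, with the following property. For every simplicial complex $L$ of dimension at most three, the resulting subdivision $L^*$ is flag and has no empty squares.

Let $L_0\subseteq L$ be a full subcomplex, and apply this to the double $L\cup_{L_0}L$. Since the subdivided double is simplicial, $L_0^*$ is full in $L^*$. Since it has no empty squares, $L_0^*$ is also {\it convex}: two vertices of $L_0^*$ with a common neighbour outside $L_0^*$ are adjacent.

\begin{prop}\label{four}
Let $n\le4$ and let $F$ be trivial. The construction can be modified, with a larger elementary abelian 2-group $E$, so that $N$ has an invariant piecewise hyperbolic metric of curvature $\le-1$.
\end{prop}

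\paragraph{Proof.} In step $j$, replace $K_j$ by the triangulation obtained by subdividing its 3-skeleton as above and coning off the 4-simplices. Give each vertex its own colour, lengthening the row $y^j$ accordingly. Each facet $B\subseteq W_j$ has dimension at most three. So it is now flag and without empty squares, and all subcomplexes of $J_j$ contained in it are full and convex in it. In particular, Section~\ref{cube} still applies.

We show that after step $j$ no empty square of facets contains a new facet $\Phi_v=B\cap D_j(v)$. Suppose $(\Phi_v,X,Y,Z)$ is one, in cyclic order. Recall that an old facet meets $\Phi_v$ if and only if it contains $v$. So $X$ and $Z$ are not both old, and we may assume that $X=\Phi_u$. There are four cases.

(i) If $Y$ and $Z$ are new, we obtain an empty square in $B$.

(ii) If $Y=\Phi_w$ and $Z$ is old, then $v,w\in Z$ and $u\notin Z$. This contradicts the convexity of $B\cap Z$.

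(iii) If $Y$ is old and $Z=\Phi_w$, then $u,w\in Y$ and $v\notin Y$. This contradicts the convexity of $B\cap Y$.

(iv) If $Y$ and $Z$ are old, then $u\in Y-Z$ and $v\in Z-Y$. So the edge $uv$ lies in neither, which contradicts the fullness of $B\cap(Y\cup Z)$.

As in Proposition~\ref{flag}, it follows that no empty square remains after step $n$. For a finite cube complex whose links are flag without empty squares, replacing the cubes by sufficiently small regular hyperbolic cubes gives a metric of curvature $\le-1$ \cite{Gr1}, \cite[Appendix I]{Da2}.

\paragraph{}The action in Proposition~\ref{four} is PL, and it can be smoothed by \cite{La1}. The argument stops at dimension four, since spheres of dimension at least four have no flag triangulation without empty squares \cite{JS}.

\section{Classifying spaces for branched covers.}\label{class}

\subsection{An acyclic group.}
Let $S_d$ be the group of bijections of $[0,1)$ which permute the $d$ intervals $[i/d,(i+1)/d)$ by translations. Then $S_d\subseteq S_{kd}$, and the union $S$ of all the $S_d$ is a locally finite group. Call a homomorphism $\phi\colon H\to S$ from a finite group {\it free} if the resulting action on $[0,1)$ is free. Every finite group has a free homomorphism. Any two are conjugate, because free $H$-sets of the same finite cardinality are isomorphic. Write $Z(\phi)$ for the centralizer of $\phi(H)$.

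\begin{lemma}\label{acyclic}
Let $\phi\colon H\to S$ be free.

{\rm(i)} The reduced integral homology of $Z(\phi)$ vanishes.

{\rm(ii)} If $\phi$ extends to a free homomorphism on $H\times\Z/\ell$, sending the generator of $\Z/\ell$ to $\gamma$, then $\gamma$ normally generates $Z(\phi)$.
\end{lemma}

\paragraph{Proof.} The group $Z(\phi)$ is the directed union of the groups $Z_d=Z(\phi)\cap S_d$, for $\phi(H)\subseteq S_d$. Here $Z_d\cong H\wr S_m$ with $m=d/|H|$.

(i) We use the familiar argument with diagonal embeddings. The inclusion $Z_d\subseteq Z_{kd}$ factors as
$$Z_d\longrightarrow (Z_d)^k\subseteq Z_d\wr S_k\subseteq Z_{kd},$$
where the first map is the diagonal. Take homology with coefficients in $\Z/p$, for a prime $p$, and let $a\in H_i(Z_d)$ with $i>0$. By the K\"unneth formula, the homology of $(Z_d)^k$ is the sum of the tensor powers $\tilde H_*(Z_d)^{\otimes I}$, for $I\subseteq\{1,\ldots,k\}$. The components $a_I$ of the image of $a$ vanish unless $1\le|I|\le i$, and they are permuted by $S_k$. So the $\binom kr$ components with $|I|=r$ have the same image in $H_i(Z_{kd})$. If $k$ is a power of $p$ larger than $i$, these binomial coefficients are divisible by $p$, and $a$ maps to zero.

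Thus $Z(\phi)$ has no reduced homology modulo any prime. Being locally finite, it has no reduced rational homology either.

(ii) For suitable $d$, we can identify $Z_d$ with $H\wr S_m$ so that $\gamma$ is a nontrivial element of $S_m$, with $m\ge5$. Its normal closure then contains the alternating group. Modulo this normal closure, the $m$ commuting copies of $H$ become equal, so the quotient of $Z_d$ is abelian. Hence so is the quotient of $Z(\phi)$ by the normal closure of $\gamma$. By (i) it is trivial.

\subsection{The classifying space.}
Write $O=O(n)$. Recall that a family of closed subgroups of a Lie group, closed under conjugation and taking subgroups, has a universal equivariant CW complex. Its fixed sets are contractible for the members of the family, and empty otherwise. It receives an equivariant map from every equivariant CW complex with stabilizers in the family (cf.\ \cite[I.6]{tD}).

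Let $\cE$ be the universal $O\times S$-space for the graphs of free homomorphisms $\phi\colon H\to S$, where $H\subseteq O$ is finite. Both $O$ and $S$ act freely on $\cE$. Put $X=\cE/S$. A point of $X^H$ lifts to a point fixed by the graph of a free $\phi$, and these $\phi$ are all conjugate. So, for finite $H$,
\begin{equation}\label{XH}
X^H\simeq BZ(\phi).
\end{equation}

Fix an element $\gamma\in S$ which generates a freely acting group of order $\ell$, and let $S'$ be its centralizer. Let $\cE'$ be the universal $O\times S'$-space for the graphs of those $\phi\colon H\to S'$ which, together with $\gamma$, define a free homomorphism on $H\times\Z/\ell$. Put $\Lambda=\cE'/S'$. For each finite $H$ such $\phi$ exist and are conjugate under $S'$. So $\Lambda^H$ is nonempty and connected.

Let $\Delta\subseteq{\mathbb C}$ be the closed unit disk. Let $\Z/\ell$ act on $\cE'$ through $\gamma$ and on $\Delta$ by rotations, and form the $O\times S$-space
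$$Y=S\times_{S'}\big((\cE'\times\Delta)/(\Z/\ell)\big).$$
Then $Y/S=\Lambda\times\Delta$, and locally over $\Lambda$ the quotient map is
\begin{equation}\label{model}
S\times_{\Z/\ell}\Delta\longrightarrow\Delta,\qquad[s,z]\mapsto z^\ell.
\end{equation}
The group $O$ acts freely on $Y$. Indeed, if $o\in O$ fixes a point, then $\phi(o)$ is a power of $\gamma$ for some $\phi$ as above, and so $o=1$.

On the part $\partial Y$ lying over $\Lambda\times\partial\Delta$, all stabilizers are graphs of free homomorphisms. So there is a cellular equivariant map $\partial Y\to\cE$. Use it to define
$$\tilde\cB=\cE\cup_{\partial Y}Y,\qquad\cB=\tilde\cB/S=X\cup(\Lambda\times\Delta).$$
Thus $O$ acts freely on $\tilde\cB$, and $\tilde\cB\to\cB$ is a principal $S$-bundle away from $\Lambda\times\{0\}$.

\begin{prop}\label{section}
Every $O$-CW complex $P$ with finite stabilizers admits an equivariant map to $\cB$.
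\end{prop}

\paragraph{Proof.} Let $H\subseteq O$ be finite. Then $\cB^H$ is obtained by attaching $\Lambda^H\times\Delta$ to $X^H$ along $\Lambda^H\times\partial\Delta$. Under (\ref{XH}), the loop $\partial\Delta$ represents $\gamma^{\pm1}$, up to conjugacy. By van Kampen's theorem and Lemma~\ref{acyclic}(ii), $\cB^H$ is simply connected.

Let $\cB'$ be obtained from $\cB$ by attaching the cone on $X$. By Lemma~\ref{acyclic}(i), $X^H$ is acyclic. So $\cB^H\to(\cB')^H$ is a homology isomorphism of simply connected spaces, hence a weak equivalence. By the equivariant Whitehead theorem, every equivariant map $P\to\cB'$ deforms into $\cB$. Apply this to the constant map to the cone point.

\subsection{Proof of Theorem \ref{finite}.}
Let $P$ be the frame bundle of $\cM$. It is a closed manifold, and an $O$-CW complex with finite stabilizers \cite{Il2}. Choose an equivariant map $f\colon P\to\cB$.

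On the open set where $f$ takes values in $\Lambda\times{\rm int}\,\Delta$, its second coordinate is an invariant function $f_2$. After a change of $f_2$ on a compact set, we may assume that it is smooth near its zero set and has $0$ as a regular value. For this, take an invariant smooth approximation and compose it with a small diffeomorphism of the disk provided by Sard's theorem. No equivariant transversality is needed, because $O$ acts trivially on $\Delta$.

Let $\tilde P=P\times_\cB\tilde\cB$. Away from $f_2^{-1}(0)$ this is a covering of $P$. Near $f_2^{-1}(0)$ it is, by (\ref{model}), locally a disjoint sum of copies of
$$\{(p,z)\mid z^\ell=f_2(p)\}.$$
So $\tilde P$ is a smooth manifold. The group $O\times S$ acts smoothly and properly on it, and $O$ acts freely. Hence $\tilde P/O$ is a smooth $n$-manifold with a proper $S$-action, whose orbit space is $P/O=M$.

Let $Q$ be a component of $\tilde P/O$, and let $F\subseteq S$ be its stabilizer. Since $M$ is connected, $Q/F=M$. Thus $F$ acts properly and cocompactly on a connected manifold, and is therefore finitely generated. Since $S$ is locally finite, $F$ is finite and $Q$ is closed.

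Finally, let $\tilde U$ be a small slice at a point $p\in P$ with stabilizer $H$. A component $\tilde V$ of its preimage in $\tilde P$ is a chart for $[Q/F]$. If $p\notin f_2^{-1}(0)$, then $\tilde V\cong\tilde U$, and its group is the graph of a homomorphism $H\to S$. Otherwise $\tilde V=\{(u,z)\mid z^\ell=f_2(u)\}$, and its group is $H\times\Z/\ell$. So $F$ acts effectively, and $[Q/F]\to\cM$ is an $\ell$-branching.

\subsection{Proof of Theorems A and B.}
For Theorem~A we may assume that $n\ge1$. Choose $(Q,F)$ by Theorem~\ref{finite} with $\ell=2$. Triangulate $Q$ equivariantly, and form the smooth manifold $N$ of Theorem~\ref{asph}. The stabilizer of $(x,y)$ in $F\times E$ is $F_x\times E_y$, and $N/E=Q$. So $[N/(F\times E)]\to[Q/F]$ is a 2-branching.

Replace $N$ by one of its components, and let $G\subseteq F\times E$ be the stabilizer of that component. This does not change the quotient orbifold. So the composite $[N/G]\to\cM$ is a 2-branching.

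By a theorem of Stone \cite{St} (see also \cite{DJ}), the universal cover of a closed piecewise Euclidean PL manifold of nonpositive curvature is homeomorphic to $\R^n$. This applies to $N$, by Theorem~\ref{asph}(ii). Hence $[N/G]=[\tilde N/\Gamma]$ with $\tilde N\cong\R^n$. A local system on this orbifold is a $\Gamma$-module, and its cohomology is that of $\Gamma$, because $\tilde N$ is contractible. Lemma~\ref{leray} now gives $H^*(\cM,\cA)\cong H^*(\Gamma,A)$, which proves Theorem~A.

For Theorem~B, let $Q$ be the given manifold and let $F$ be trivial. Apply Theorem~\ref{asph}, or Proposition~\ref{four} for the second assertion. Then pass to a component of $N$ and its stabilizer in $E$.

\begin{thebibliography}{99}

\bibitem{Da1} M.W. Davis, Groups generated by reflections and aspherical manifolds not covered by Euclidean space, {\it Ann.\ of Math.} 117 (1983), 293--324.

\bibitem{Da2} M.W. Davis, {\it The Geometry and Topology of Coxeter Groups}, Princeton University Press, 2008.

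\bibitem{DJ} M.W. Davis and T. Januszkiewicz, Hyperbolization of polyhedra, {\it J. Differential Geom.} 34 (1991), 347--388.

\bibitem{tD} T. tom Dieck, {\it Transformation Groups}, de Gruyter, 1987.

\bibitem{GS} A. Geraschenko and M. Satriano, Torus quotients as global quotients by finite groups, {\it J. London Math.\ Soc.} 92 (2015).

\bibitem{Gr1} M. Gromov, Hyperbolic groups, in: {\it Essays in Group Theory}, Springer, 1987, 75--263.

\bibitem{Gr2} M. Gromov, Manifolds: where do we come from? What are we? Where are we going?, in: {\it The Poincar\'e Conjecture}, Clay Math.\ Proc.\ 19, 2014.

\bibitem{HLMW} H.M. Hilden, M.T. Lozano, J.M. Montesinos and W.C. Whitten, On universal groups and three-manifolds, {\it Invent.\ Math.} 87 (1987), 441--456.

\bibitem{Il1} S. Illman, Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group, {\it Math.\ Ann.} 233 (1978), 199--220.

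\bibitem{Il2} S. Illman, The equivariant triangulation theorem for actions of compact Lie groups, {\it Math.\ Ann.} 262 (1983), 487--501.

\bibitem{JS} T. Januszkiewicz and J. \'Swi\c{a}tkowski, Hyperbolic Coxeter groups of large dimension, {\it Comment.\ Math.\ Helv.} 78 (2003), 555--583.

\bibitem{Kim} R. Kim, Every finite CW-complex is the classifying space for proper bundles of a virtual Poincar\'e duality group, preprint, 2012.

\bibitem{KV} A. Kresch and A. Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, {\it Bull.\ London Math.\ Soc.} 36 (2004), 188--192.

\bibitem{La1} C. Lange, Equivariant smoothing of piecewise linear manifolds, {\it Math.\ Proc.\ Cambridge Philos.\ Soc.} 164 (2018).

\bibitem{La2} C. Lange, When is the underlying space of an orbifold a manifold?, {\it Trans.\ Amer.\ Math.\ Soc.} 372 (2019).

\bibitem{Le} I.J. Leary, A metric Kan--Thurston theorem, {\it J. Topol.} 6 (2013), 251--284.

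\bibitem{LN} I.J. Leary and B.E.A. Nucinkis, Every CW-complex is a classifying space for proper bundles, {\it Topology} 40 (2001), 539--550.

\bibitem{MP} I. Moerdijk and D.A. Pronk, Simplicial cohomology of orbifolds, {\it Indag.\ Math.} 10 (1999), 269--293.

\bibitem{PP} D. Panov and A. Petrunin, Telescopic actions, {\it Geom.\ Funct.\ Anal.} 22 (2012), 1814--1831.

\bibitem{Pa} J. Pardon, Enough vector bundles on orbispaces, {\it Compos.\ Math.} 158 (2022).

\bibitem{PS} P. Przytycki and J. \'Swi\c{a}tkowski, Flag-no-square triangulations and Gromov boundaries in dimension 3, {\it Groups Geom.\ Dyn.} 3 (2009), 453--468.

\bibitem{St} D.A. Stone, Geodesics in piecewise linear manifolds, {\it Trans.\ Amer.\ Math.\ Soc.} 215 (1976), 1--44.

\end{thebibliography}
\end{document}
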